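\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\CH}{\mathcal{CH}}
\newcommand{\sfL}{\mathsf L}
\newcommand{\sfT}{\mathsf T}
\newcommand{\sfm}{\mathsf m}
\newcommand{\bhm}{\mathfrak m}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
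\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Riem}{\mathrm{Riem}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[2]{\smallskip\textit{\underline{Step #1:} #2.}}

\begin{document}

\title[Instability of the Kerr--de Sitter Cauchy horizon]{Nonlinear instability of the Kerr--de Sitter Cauchy horizon in the full subextremal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cauchy horizon of every rotating subextremal Kerr--de Sitter black hole is nonlinearly unstable under smooth vacuum perturbations, at the regularity of Christodoulou's formulation of strong cosmic censorship. We construct a smooth family of solutions of the constraint equations, with parameter $\eps$, whose developments stay uniformly $\cO(\eps)$-close to the black hole while the $L^2$ norm of the connection near the Cauchy horizon exceeds any prescribed power of $\eps^{-1}$, in every bounded frame. The proof combines two results. The first produces a gravitational quasinormal mode at the trapped set which decays too slowly to be of class $H^1$ at the Cauchy horizon. The second describes the nonlinear evolution in the direction of such a mode to all orders in $\eps$, down to polynomially small distances from the Cauchy horizon. Neither symmetry nor mode stability is assumed.
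\end{abstract}

\maketitle

\section{Introduction}
\label{SI}

This paper consists of a spectral half (\S\ref{SQ}) and a nonlinear half (\S\ref{SN}). In the former, we use the trapped set of a Kerr--de Sitter black hole to produce a slowly decaying solution of the linearized Einstein equations. In the latter, we follow the full Einstein evolution in the direction of such a solution until it is extremely close to the Cauchy horizon. Together (\S\ref{SA}), they show that this horizon is nonlinearly unstable for all subextremal parameters.

The motivation is strong cosmic censorship. In Christodoulou's formulation \cite{Chr09}, it predicts that generic solutions cannot be continued across a Cauchy horizon with a square integrable connection. This is delicate when the cosmological constant $\Lambda$ is positive, since the exponential decay of perturbations then competes with the blue-shift. For smooth perturbations of nearly extremal charged black holes, the decay appears to win \cite{CCDHJ18}. We shall see that for rotating vacuum black holes it does not.

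Fix $\Lambda,\bhm,a>0$ such that
\[
  \mu(r)=(r^2+a^2)\Bigl(1-\frac{\Lambda r^2}{3}\Bigr)-2\bhm r
\]
has four distinct real roots $r_n<0<r_-<r_+<r_c$. (The sign of $a$ is immaterial, and for $a=0$ there is no Cauchy horizon.) The Kerr--de Sitter metric $g$ solves
\begin{equation}
\label{EqEin}
  \cE(g):=\Ric(g)-\Lambda g=0
\end{equation}
on $M=\R_{t_*}\times(r_-,\infty)_r\times\Sph^2$, and the level sets of $t_*$ are spacelike. In the black hole interior $r<r_+$ there are coordinates $(u,r,y)$, $y\in\Sph^2$, in which $g$ extends analytically across the Cauchy horizon $\CH=\{r=r_-\}$; see \S\ref{SsCoord}. Pointwise and $L^2$ norms refer to a Riemannian metric which is invariant under time translations and rotations about the axis, and which is smooth up to $\CH$. Given $u_0\in\R$ and $r_2>r_c$, let
\[
  \cD=\{t_*\geq0,\ r\leq r_2\}\setminus\{r<r_+,\ u+r<u_0\},\qquad \cD_T=\cD\cap\{t_*\leq T\}.
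\]
The initial surface $\Sigma_0=\cD\cap\{t_*=0\}$ is compact and crosses the event and cosmological horizons. The compact sets $\cD_T$ exhaust $\cD$, and as $T\to\infty$ they approach the piece $\cC=\CH\cap\{u+r>u_0\}$ of the Cauchy horizon.

\begin{thm}
\label{ThmMain}
There is a smooth family $d_\eps$, $0\leq\eps<\eps_0$, of smooth solutions of the vacuum constraint equations on $\Sigma_0$, with $d_0$ the data of $g$, which has the following property. For every $N_0\in\mathbb N$ there is $\Theta>0$ such that for all small $\eps>0$, and with $T=\Theta\log\eps^{-1}$, the data $d_\eps$ have a smooth development $(\cD_T,g_\eps)$ solving \eqref{EqEin} for which:
\begin{enumerate}
\item {\rm(The metric stays close.)} $\sup_{\cD_T}|g_\eps-g|\leq C\eps$, with $C$ independent of $\eps$.
\item {\rm(The connection does not, in any frame.)} Let $\cU$ be an open subset of the extended spacetime which meets $\cC$, and let $C_0\geq1$. If $\eps$ is sufficiently small, then for every smooth frame $e_0,\ldots,e_3$ on $\cU\cap\cD_T$ which, together with its coframe $e^0,\ldots,e^3$, is bounded by $C_0$, the connection one-forms $\Gamma^i_j=e^i(\nabla^{g_\eps}e_j)$ satisfy
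\[
  \|\Gamma\|_{L^2(\cU\cap\cD_T)}\geq\eps^{-N_0}.
\]
\end{enumerate}
\end{thm}

In particular, no uniformly bi-Lipschitz change of coordinates makes the metrics $g_\eps$ bounded in $H^1$ near any point of $\cC$, although their data converge in $C^\infty$ to those of a metric which is analytic there.

\begin{rmk}
Theorem~\ref{ThmMain} is an instability theorem, and it falls short of strong cosmic censorship in two respects. For each $\eps>0$ we stop at a distance from $\CH$ which is a large power of $\eps$, so we do not prove that an individual development is inextendible. Moreover, the data $d_\eps$ are special rather than generic.
\end{rmk}

We next describe the two halves. Write $x=r-r_-$, let $\kappa$ be the surface gravity of $\CH$, and put $\sfL=D_g\cE$. Let $\sfT h=D_g\Riem(h)(\ell,\sfm,\ell,\sfm)$ be the gauge-invariant linearized curvature component associated with the principal null direction $\ell$ transversal to $\CH$; see \S\ref{SsCoord}.

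\begin{thm}
\label{ThmMode}
There exist $\beta\in(0,\frac12)$ and a smooth solution of $\sfL h=0$ on $M$ which is the real part of a mode of fixed azimuthal number and frequency $\sigma$, $\Im\sigma=-\kappa\beta$, with the following properties. Near $\CH$ we have $h=h'+\Re(x^\zeta h'')$, where $\Re\zeta=\beta$ and $h',h''$ are smooth up to $\CH$. Away from the axis,
\begin{equation}
\label{EqTh}
  \sfT h=x^{\bar\zeta-2}\Psi+\cO(x^{\beta-1}),
\end{equation}
where the smooth function $\Psi=\Psi(u,y)$ is non-zero on a dense set.
\end{thm}

This mode is concentrated at the prograde equatorial photon orbit. Its decay rate is close to $\lambda/2$, where $\lambda$ is the Lyapunov exponent of the orbit, and we prove that $\lambda<\kappa$ for all subextremal parameters. Geometric optics does not detect $\Psi$, because the rays which leave this orbit cross $\CH$ transversally instead of running alongside it. We obtain $\Psi\neq0$ from the monodromy of the radial equation.

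The nonlinear result, Theorem~\ref{ThmNon}, produces solutions $g_\eps\sim g+\eps h_1+\eps^2h_2+\cdots$ with $h_1$ gauge equivalent to $h$. There are two difficulties. First, $\sfL$ may have growing modes, as far as we know. We avoid them by choosing every $h_k$ to be a finite sum of decaying generalized modes, which determines the Taylor series of the data. Second, the perturbation is not small in $C^1$ in the region which matters. We find a gauge in which all $h_k$ are nonetheless \emph{bounded} up to $\CH$; the mechanism is that the leading part of the metric at $\CH$ is a plane wave, whose Ricci tensor has only one component. After this, a crude energy estimate controls the remainder down to $x=\eps^C$ for any $C$.

Our starting point is the work of Hintz \cite{Hin21} on normally hyperbolic trapping in dynamical spacetimes. Its estimates show that trapping is compatible with decay at rates below half the minimal expansion rate, and they enter his proof of the stability of subextremal Kerr black holes \cite{Hin26}; see Szeftel \cite{Sze26} for a different proof. Here we use the opposite side of this threshold: trapping also prevents faster decay. For $\Lambda>0$, the exterior is known to be nonlinearly stable for small $a$ \cite{HV18}, and in the full range conditionally on mode stability \cite{HPV25}. We use neither result.

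For $\Lambda=0$, much is known about the interior. Dafermos--Luk \cite{DL25} proved the $C^0$ stability of the Kerr Cauchy horizon. Luk--Sbierski \cite{LS26} and Gurriaran \cite{Gur26} derived its nonlinear instability from assumptions on polynomial tails, and generic $C^1$ inextendibility near Kerr is the subject of \cite{OAI26}. For $\Lambda>0$ there are no such tails. Hintz--Vasy \cite{HV17} showed that the regularity of linear waves at $\CH$ improves with the spectral gap, and Dafermos--Shlapentokh-Rothman \cite{DSR18} proved linear $H^1$ blow-up for \emph{rough} data.

The closest earlier work is by Dias--Eperon--Reall--Santos \cite{DERS18}, who predicted the linear instability for smooth data. The choice of the prograde orbit and the use of $\sfT h$ to exclude all gauges are theirs. They found the modes by a formal WKB argument and numerically, checked $\lambda<\kappa$ by plotting it, and assumed that the singular coefficient is non-zero. We prove these three facts since we need them. Rigorous constructions of such modes for $a=0$ and for small $a$ are due to S\'a Barreto--Zworski \cite{SBZ97}, whose complex scaling we borrow, and Dyatlov \cite{Dya12}. The idea of proving nonlinear instability from a high order approximate solution and a crude stability estimate is due to Grenier \cite{Gre00}.

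The paper is organized as follows.
\begin{itemize}
\item In \S\ref{SQ}, we study the photon orbit and its modes, and prove Theorem~\ref{ThmMode}.
\item In \S\ref{SN}, we construct nonlinear solutions tangent to a decaying mode.
\item In \S\ref{SA}, we deduce Theorem~\ref{ThmMain}.
\end{itemize}
Apart from the notation of \S\ref{SsCoord}, \S\ref{SN} does not depend on \S\ref{SQ}.

\section{Quasinormal modes at the prograde photon orbit}
\label{SQ}

\subsection{Coordinates}
\label{SsCoord}

Let $b=1+\frac{\Lambda a^2}{3}$, $c=1+\frac{\Lambda a^2}{3}\cos^2\theta$, and $\varrho^2=r^2+a^2\cos^2\theta$. We normalize $t$ so that
\[
  g=\varrho^2\Bigl(\frac{dr^2}{\mu}+\frac{d\theta^2}{c}\Bigr)+\frac{c\sin^2\theta}{\varrho^2}\Bigl(a\,dt-\frac{r^2+a^2}{b}d\phi\Bigr)^2-\frac{\mu}{\varrho^2}\Bigl(dt-\frac{a\sin^2\theta}{b}d\phi\Bigr)^2.
\]
Put $dr_*=(r^2+a^2)\mu^{-1}dr$, $t_\pm=t\pm r_*$, and $\phi_\pm=\phi\pm\int ab\mu^{-1}dr$. Then
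\begin{equation}
\label{EqDual}
  \varrho^2g^{-1}=\mu\pa_r^2\pm2\pa_r\bigl((r^2+a^2)\pa_{t_\pm}+ab\,\pa_{\phi_\pm}\bigr)+c\,\pa_\theta^2+\frac{(a\sin^2\theta\,\pa_{t_\pm}+b\,\pa_{\phi_\pm})^2}{c\sin^2\theta}.
\end{equation}
The manifold $M$ is covered by the `$+$' chart on $r_-<r<r_c$ and the `$-$' chart on $r>r_+$. Since $\mu<r^2+a^2$, the functions $t_+-r$ and $t_-+r$ have timelike differentials, and so does $t+2r_*$ near $r_-$. By taking convex combinations of these differentials, we obtain a time function $t_*=t+F(r)$ on $M$ which, up to constants, equals $t+2r_*$ near $r_-$, $t_+-r$ near $r_+$, and $t_-+r$ near and beyond $r_c$.

In the interior, we use the `$-$' coordinates once more; they extend $g$ across $\CH$. Set
\[
  u=t_-,\qquad x=r-r_-,\qquad \kappa=\frac{|\mu'(r_-)|}{2(r_-^2+a^2)},\qquad \Omega=\frac{ab}{r_-^2+a^2},
\]
and let $y\in\Sph^2$ have polar coordinates $(\theta,\phi_--\Omega u)$. Indices $A,B$ refer to local coordinates on $\Sph^2$. In the coordinates $(u,x,y)$ the metric is smooth up to $x=0$ and independent of $u$, and with $\varpi(y)=(r_-^2+a^2\cos^2\theta)/(r_-^2+a^2)$ we have
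\begin{equation}
\label{EqCHMetric}
  g_{xx}=0,\qquad g_{ux}=-\varpi,\qquad g_{uu}=2\kappa\varpi x+\cO(x^2),\qquad g_{uA}=\cO(x).
\end{equation}
Both $r$ and $u+r$ decrease to the future in the interior. Hence the boundary of $\cD_T$ consists of $\Sigma_0$ and of spacelike future boundaries. Near $\CH$,
\begin{equation}
\label{EqTime}
  t_*=u+\tfrac{3}{2\kappa}\log x^{-1}+(\text{a smooth function of }x),
\end{equation}
and therefore $x\gtrsim e^{-2\kappa T/3}$ on $\cD_T$.

The vector field $\ell=\pa_x$ is a principal null direction, and $\nabla_\ell\ell=0$. Together with
\[
  \sfm=\frac{1}{\sqrt2(r+ia\cos\theta)}\Bigl(\sqrt c\,\pa_\theta+\frac{i(a\sin^2\theta\,\pa_t+b\,\pa_\phi)}{\sqrt c\sin\theta}\Bigr)
\]
it forms part of the Kinnersley frame, which is smooth up to $\CH$ away from the axis. Since $g$ is of Petrov type D, we have $\Riem(\ell,\sfm,\ell,\sfm)=0$, and $\sfT\cL_Xg=0$ for all vector fields $X$. As $\sfm x=0$, the only term of $\sfT h$ with two $x$-derivatives is $-\frac12\pa_x^2h(\sfm,\sfm)$.

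\subsection{The photon orbit}

The function $(a+\sqrt\mu)/r^2$ attains its maximum $\omega$ over $[r_+,r_c]$ at an interior point $r_0$, since $\sqrt\mu$ has infinite slope at the endpoints. This is the radius of the prograde photon orbit. Define
\[
  K_0(r)=\omega r^2-a,\qquad \omega_1=\sqrt{\omega^2+\Lambda/3},\qquad p(r)=\omega_1(r-r_0)\sqrt{r(r+2r_0)},
\]
and $p_0=p'(r_0)=\sqrt3\,\omega_1r_0$.

\begin{lemma}
\label{LemmaOrbit}
\begin{enumerate}
\item $K_0^2-\mu=p^2$, and $p_0^2=1+2a\omega-\Lambda a^2/3$.
\item $K_0>0$ and $p'>0$ on $[r_+,r_c]$. Furthermore, $K_0(r_n)>0>K_0(r_-)$.
\item The Lyapunov exponent $\lambda:=\dfrac{p_0K_0(r_0)}{r_0^2+a^2+aK_0(r_0)}$ satisfies $0<\lambda<\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the definition of $\omega$, we have $K_0\geq\sqrt\mu$ on $[r_+,r_c]$, with equality at $r_0$. Thus $r_0$ is a double root of
\[
  K_0^2-\mu=r\bigl(\omega_1^2r^3-(1+2a\omega-\Lambda a^2/3)r+2\bhm\bigr).
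\]
The cubic has no quadratic term, so its third root is $-2r_0$. This proves (1). Since $p\neq0$ at $r_+$ and $r_c$, it also gives $K_0>0$ on $[r_+,r_c]$. The roots of $\mu$ sum to zero, so $|r_n|>r_+$ and $K_0(r_n)>0$.

The remaining claims are scale invariant, so we take $r_0=1$. For $r>0$,
\[
  p'=\omega_1\frac{2r^2+2r-1}{(r^2+2r)^{1/2}},\qquad p''=\omega_1\frac{2r^3+6r^2+3r+1}{(r^2+2r)^{3/2}}>2\omega_1>K_0'';
\]
the first inequality holds because the square of the numerator exceeds $4(r^2+2r)^3$ by $8r^3+21r^2+6r+1$. Hence $K_0+p$ is strictly convex and $K_0-p$ is strictly concave. As $K_0+p$ is negative at $0$, it has only one positive zero, namely $r_+$. From $\mu=(K_0+p)(K_0-p)$ we conclude that $K_0(r_-)=p(r_-)<0$. Next, $\omega_1r_+^2>K_0(r_+)=-p(r_+)$ gives $r_+^3>(1-r_+)^2(r_++2)$, that is, $r_+>\frac23$. Thus $p'>0$ on $[r_+,r_c]$, and (2) is proved.

For (3), let $Y=\sqrt{r_-(r_-+2)/3}\geq r_-$, so that $|p(r_-)|=p_0(1-r_-)Y$. By concavity,
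\[
  |\mu'(r_-)|=2|p(r_-)|\,(K_0-p)'(r_-)>2|p(r_-)|\frac{K_0(1)}{1-r_-}=2p_0YK_0(1).
\]
Since $\lambda=p_0K_0(1)/(1+a\omega)$, it suffices to show that $Y(1+a\omega)>r_-^2+a^2$. The equation $K_0(r_-)=p(r_-)$ reads $a=\omega r_-^2+p_0(1-r_-)Y$. Therefore
\begin{align*}
  Y(1+a\omega)-r_-^2-a^2&=(1+a\omega)(Y-r_-^2)-ap_0(1-r_-)Y\\
  &\geq(1-r_-)Y(1+a\omega-ap_0).
\end{align*}
Now $a<\omega$ because $K_0(1)>0$. Thus $3\omega^2<p_0^2<1+2a\omega<1+2\omega^2$, which gives $a<\omega<1$. Since also $p_0<1+a\omega$, the last factor is positive.
\end{proof}

\subsection{Modes of the Teukolsky equation}

Let $s=-2$. In the Kinnersley frame, the spin $s$ Teukolsky equation has the separated solutions $\Phi=e^{-i\sigma t+im\phi}\mu(r)v(r)S(\theta)$, where, with $K=(r^2+a^2)\sigma-abm$,
\begin{gather}
\label{EqRad}
  (\mu v')'+\Bigl(\frac{(K-is\mu'/2)^2}{\mu}+2isK'-6\Lambda r^2-E\Bigr)v=0,\\
\label{EqAng}
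  H(\sigma)S=ES,\qquad H(\sigma)=-\frac1{\sin\theta}\pa_\theta\,c\sin\theta\,\pa_\theta+W,\\
\nonumber
  W=\frac{\bigl(bm-a\sigma\sin^2\theta+s\cos\theta\,(1+\frac{\Lambda a^2}{3}\cos2\theta)\bigr)^2}{c\sin^2\theta}+4sa\sigma\cos\theta+6\Lambda a^2\cos^2\theta;
\end{gather}
see \cite{STU98,DS13}. (Conventions for $E$ differ by additive constants, which play no role below.) The roots $r_j$ of $\mu$ are regular singular points of \eqref{EqRad}, with exponents $\pm\alpha_j$,
\[
  \alpha_j=\frac{iK(r_j)}{\mu'(r_j)}+\frac s2.
\]
The Kinnersley frame is regular at the cosmological and Cauchy horizons, and it has to be boosted by the factor $\mu$ at the event horizon. Thus $\Phi$ defines a smooth section of the spin $s$ line bundle over $M$ provided $S$ is regular at the poles and $v$ is a Frobenius solution with exponent $-\alpha_+$ at $r_+$ and exponent $\alpha_c$ at $r_c$.

\begin{prop}
\label{PropQNM}
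Let $n=bm/(1+a\omega)$. For all large $m\in\mathbb N$, there is such a smooth solution $\Phi$ with $\sigma=n\omega+\frac{1-i}{2}\lambda+o(1)$. Near $\CH$ it has the form
\[
  \Phi=\Phi'+x^{\zeta+2}\Phi'',\qquad\zeta=i(\sigma-m\Omega)/\kappa,
\]
where $\Phi',\Phi''$ are smooth up to $\CH$, and $\Phi''\neq0$ on a dense subset of $\CH$.
\end{prop}

\begin{proof}
Write $\sigma=n\omega+z$, with $z$ in a fixed disc around $\frac{1-i}2\lambda$. All estimates will be uniform in $z$. We have $K=nK_0+(r^2+a^2)z$. Put $\eta_j=K_0(r_j)/\mu'(r_j)$, which is non-zero by Lemma~\ref{LemmaOrbit}. Then $\Im\alpha_j=n\eta_j+\cO(1)$, so $2\alpha_j\notin\Z$ for large $n$.

\step{1}{the angular equation} We realize $H(\sigma)$ on $L^2(\sin\theta\,d\theta)$ through its quadratic form; its eigenfunctions are then regular at the poles. By Lemma~\ref{LemmaOrbit}(1),
\[
  V:=\frac{(1+a\omega\cos^2\theta)^2}{c\sin^2\theta}-1=\frac{p_0^2\cos^2\theta+a^2\omega_1^2\cos^4\theta}{c\sin^2\theta}
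\]
is comparable to $\cot^2\theta$. For $z=0$, we have $W-n^2=n^2V(1+\cO(n^{-1/2}))+\cO(n^{1/2})$. By the min-max principle and the harmonic approximation \cite{Sim83}, the two lowest eigenvalues of the self-adjoint operator $H_n=n^{-1}(H(n\omega)-n^2)$ tend to $p_0$ and $3p_0$. Moreover, $\cos^2\theta\lesssim n^{-1}(H_n+1)$ as forms. For general $z$,
\[
  n^{-1}(H(\sigma)-n^2)+2az=H_n+\cO(\cos^2\theta+n^{-1}),
\]
where the last term is a multiplication operator which is holomorphic in $z$. Its form bound relative to $H_n+1$ is $\cO(n^{-1})$. Analytic perturbation theory \cite[Chapter~VII]{Kat66} thus provides a simple eigenvalue of $H(\sigma)$, holomorphic in $z$, with
\begin{equation}
\label{EqE}
  E=n^2+n(p_0-2az)+o(n).
\end{equation}

\step{2}{the radial equation} Let $\xi=\int_{r_0}^r\mu^{-1}dr$. With \eqref{EqE}, equation \eqref{EqRad} becomes $\pa_\xi^2v+Uv=0$, where
\begin{gather*}
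  U=n^2p^2+nU_1+o(n),\\
  U_1=2K_0\bigl((r^2+a^2)z-is\mu'/2\bigr)+\mu(2isK_0'+2az-p_0).
\end{gather*}
At $r_0$ we have $\mu=K_0^2$ and $\mu'=2K_0K_0'$, so the terms involving $s$ cancel there. With $\gamma_0=p_0K_0(r_0)^2$, we find
\[
  p=\gamma_0\xi+\cO(\xi^2),\qquad U_1(r_0)=\gamma_0(2z/\lambda-1).
\]

Near $r_j$, $j=+,c$, the radius is a holomorphic function of $e^{\mu'(r_j)\xi}$. Hence $r(\xi)$ extends holomorphically to a double sector around $\R$, in which it converges exponentially at infinity. Regard $p$ as a function of $\xi$. Uniformly for $\tau\in\R$,
\[
  p(e^{i\vartheta}\tau)=p(\tau)\bigl(1+i\vartheta\tau p'(\tau)/p(\tau)+\cO(\vartheta^2)\bigr),
\]
and $\tau p'/p\geq0$ by Lemma~\ref{LemmaOrbit}(2). We fix a small $\vartheta>0$ and work on the line $\xi=e^{i\vartheta}\tau$, using the variable $X=(n\gamma_0)^{1/2}\tau$. For a large fixed $X_0$, we then have
\[
  (n\gamma_0)^{-1}\Im(e^{2i\vartheta}U)\gtrsim\min(X^2,n),\qquad|X|\geq X_0.
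\]

Let $v_c$ be the Frobenius solution with exponent $\alpha_c$ at $r_c$; it is holomorphic in $z$. Since $K_0(r_c)>0$, it decays exponentially as $X\to\infty$. Multiplying the equation by $\bar v_c$ and integrating gives
\begin{equation}
\label{EqFlux}
  \Im(\bar v_c\,\pa_Xv_c)(X_0)\gtrsim\int_{X_0}^\infty\min(X^2,n)|v_c|^2\,dX.
\end{equation}
In particular $v_c(X_0)\neq0$. Normalize the Cauchy data of $v_c$ at $X_0$ to have length one. As $n\to\infty$ and $z$ converges, a subsequence converges locally uniformly to a non-zero solution of
\[
  \pa_X^2Y+e^{2i\vartheta}\bigl(e^{2i\vartheta}X^2+2z/\lambda-1\bigr)Y=0.
\]
By \eqref{EqFlux} and Fatou's lemma, $Y\in L^2([X_0,\infty))$ and $Y(X_0)\neq0$. So $Y$ is a multiple of the parabolic cylinder function
\[
  Y_\nu(X)=D_\nu\bigl(\sqrt2\,e^{i(\vartheta-\pi/4)}X\bigr),\qquad\nu=\frac{iz}{\lambda}-\frac{1+i}2.
\]
It follows that $v_c/v_c(X_0)\to Y_\nu/Y_\nu(X_0)$ in $C^1$, locally uniformly in $(X,z)$.

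Since $K_0(r_+)>0$, the Frobenius solution $v_+$ with exponent $-\alpha_+$ at $r_+$ decays as $X\to-\infty$. The same argument gives $v_+/v_+(-X_0)\to Y_\nu(-X)/Y_\nu(X_0)$. The Wronskian of the two limits is a non-vanishing multiple of $1/\Gamma(-\nu)$, so it has a simple zero at $z=\frac{1-i}2\lambda$. By Hurwitz's theorem, $v_+$ and $v_c$ are proportional for some $z=\frac{1-i}2\lambda+o(1)$. This constructs $\Phi$.

\step{3}{the singular coefficient} Up to a non-zero constant, the radial function in the interior is the continuation of $v$ through the upper half plane. Near $r_-$ it is a combination of the Frobenius solutions with exponents $\pm\alpha_-$. In the coordinates $(u,x,y)$, the exponent $\alpha_-$ contributes a smooth function to $\Phi$, and the exponent $-\alpha_-$ contributes $x^{-2\alpha_-}=x^{\zeta+2}$ times a smooth function. Since $S$ is analytic in $(0,\pi)$, it remains to show that the second coefficient is non-zero.

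We use that infinity is a removable singularity of \eqref{EqRad}, as observed in \cite{STU98}. Indeed, $\mu=-\frac\Lambda3r^4(1+\cO(r^{-2}))$. The coefficient of $v$ in \eqref{EqRad} is $-\frac{2\Lambda}3r^2+\cO(1)$, because the terms $-isK\mu'/\mu$ and $2isK'$ cancel at order $r$. The equation for $rv$, written in the variable $1/r$, therefore has holomorphic coefficients at $1/r=0$. Thus the product of the monodromies around $r_n,r_-,r_+,r_c$ is the identity.

Suppose that the second coefficient vanishes. Then $v$ is an eigenvector of the monodromies around $r_-,r_+,r_c$, and hence also of the one around $r_n$. Multiplying the four eigenvalues gives $\alpha_--\alpha_++\alpha_c\pm\alpha_n\in\Z$ for one choice of sign, so
\[
  n(\eta_--\eta_++\eta_c\pm\eta_n)=\cO(1).
\]
The $\eta_j$ are the residues of $K_0/\mu=\cO(r^{-2})$, so they sum to zero. The expression in parentheses thus equals $-2\eta_+$ or $-2(\eta_++\eta_n)$. Both are non-zero, since $K_0$ and $\mu'$ are positive at $r_+$ and at $r_n$. For large $n$, this is a contradiction.
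\end{proof}

To pass to a metric perturbation, we use the Hertz potential construction of Wald \cite{Wal78}; see \cite{DS13,BGL25} for $\Lambda\neq0$. It provides a second order differential operator $\cS^\dagger$, from sections of the spin $-2$ line bundle to complex symmetric 2-tensors, such that $\sfL\cS^\dagger\Phi=0$ whenever $\Phi$ solves the spin $-2$ Teukolsky equation. This operator is built covariantly from the principal null directions, so it commutes with the Killing fields and has smooth coefficients on $M\cup\CH$. Its principal symbol at a covector $\eta$ is a non-zero multiple of $(\eta(\ell)\sfm^\flat-\eta(\sfm)\ell^\flat)^{\otimes2}$.

\begin{proof}[Proof of Theorem~\ref{ThmMode}]
By Lemma~\ref{LemmaOrbit}(3), we can fix $m$ so large that $\beta=\Re\zeta=-\Im\sigma/\kappa$ lies in $(0,\frac12)$. Let $h=\Re\cS^\dagger\Phi$. Then $h=h'+\Re(x^\zeta h'')$, where on $\CH$ the tensor $h''$ is a non-zero multiple of $(\zeta+2)(\zeta+1)\Phi''\,\sfm^\flat\otimes\sfm^\flat$. As $g(\sfm,\sfm)=0$ and $g(\sfm,\bar\sfm)=1$, the leading singular term of $h(\sfm,\sfm)$ is a non-zero multiple of $x^{\bar\zeta}\,\overline{\Phi''}$. Differentiating twice in $x$ and using $\zeta(\zeta-1)\neq0$ gives \eqref{EqTh}.
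\end{proof}

\section{Nonlinear solutions tangent to a decaying mode}
\label{SN}

\subsection{Function spaces and statement of the result}

Fix $\beta\in(0,\frac12)$. Denote by $\cQ$ the space of finite sums of smooth tensor fields $h$ on $M$ which satisfy
\begin{equation}
\label{EqGenMode}
  (\cL_{\pa_t}+i\varsigma)^Jh=0,\qquad(\cL_{\pa_\phi}-im')h=0
\end{equation}
for some $J\in\mathbb N$, $m'\in\Z$, and $\varsigma\in\C$ with $\Im\varsigma\leq-\kappa\beta$. This space is closed under complex conjugation, tensor products, contractions, and covariant differentiation. Linear equations which commute with the two Killing fields can be treated for each pair $(\varsigma,m')$ separately. Near $\CH$, a solution of \eqref{EqGenMode} is a polynomial in $u$ times $e^{-i(\varsigma-m'\Omega)u}$.

Let $D=x\pa_x$. In this section, the notation $w=\cO(x^q)$ means that $w$ and all its derivatives along $\pa_u$, $D$, $\pa_{y^A}$ are bounded by multiples of $x^q$ as $x\to0$, uniformly when $u$ is bounded from below. We write $\cA^q$ for the space of tensors whose components in the coframe
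\[
  x^{1/2}du,\qquad x^{-1/2}dx,\qquad dy^A
\]
are $\cO(x^q)$, and we put $\cA^{q-}=\bigcap_{\delta>0}\cA^{q-\delta}$. For a symmetric 2-tensor with $h(\pa_x,\cdot)=0$, membership in $\cA^q$ means
\[
  h_{AB}=\cO(x^q),\qquad h_{uA}=\cO(x^{q+1/2}),\qquad h_{uu}=\cO(x^{q+1}).
\]
Finally, $\cB\subset\cA^0$ is the space of symmetric 2-tensors which near $\CH$ have the form
\begin{equation}
\label{EqB}
  h=x\,h^0_{uu}(u,y)\,du^2+h^0_{AB}(u,y)\,dy^Ady^B+h^1,\qquad h^1\in\cA^{\beta-},\quad h^1(\pa_x,\cdot)=0.
\end{equation}
The components of such a tensor in the coordinates $(u,x,y)$ are smooth up to $\CH$ modulo $\cO(x^{\beta-\delta})$, for every $\delta>0$.

\begin{thm}
\label{ThmNon}
Let $h\in\cQ\cap\bigcup_q\cA^q$ be a real solution of $\sfL h=0$. Then there exist real tensors $h_1,h_2,\ldots\in\cQ\cap\cB$, with $h_1=h+\cL_Xg$ for some vector field $X$, and a smooth family $d_\eps$ of smooth vacuum data on $\Sigma_0$, with $d_0$ the data of $g$, such that the following holds. For every $\Theta>0$ there is $N$ such that for all small $\eps>0$, and with $T=\Theta\log\eps^{-1}$, the data $d_\eps$ have a smooth development $(\cD_T,g_\eps)$ with
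\begin{equation}
\label{EqExp}
  g_\eps=g+\sum_{k=1}^N\eps^kh_k+w_\eps,\qquad\|w_\eps\|_{C^2(\cD_T)}\leq\eps^2.
\end{equation}
\end{thm}

The spaces $\cA^q$ are adapted to the \emph{scaled charts}
\begin{equation}
\label{EqScaled}
  u=u_1+\hat u,\qquad x=x_0\hat x,\qquad y=y_0+x_0^{1/2}\hat y,
\end{equation}
in which we divide all metrics by $x_0$. If $h\in\cA^q$, then $h/x_0$ is of size $x_0^q$ in $C^\infty$ in these charts, and each derivative in $\hat y$ gains a factor $x_0^{1/2}$. By \eqref{EqCHMetric},
\[
  g-g_\flat\in\cA^{1/2},\qquad g_\flat=\varpi\,(2\kappa x\,du^2-2\,du\,dx)+g_{AB}|_{x=0}\,dy^Ady^B.
\]
The Ricci tensor is invariant under constant rescalings of the metric. Consequently, the $k$-linear Taylor coefficient of $\cE$ at $g$ maps $\cA^{q_1}\times\cdots\times\cA^{q_k}$ into $\cA^{q_1+\cdots+q_k-1}$. Modulo a gain of $x^{1/2}$, it can be computed by replacing $g$ by $g_\flat$, dropping $\Lambda$, and treating $y$ as a parameter. In particular,
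\begin{equation}
\label{EqModel}
  \sfL-\sfL_0\colon\cA^q\to\cA^{q-1/2},
\end{equation}
where $\sfL_0$ is the linearized Ricci operator of $g_\flat$, with the coefficients frozen in $y$ and all $y$-derivatives dropped.

The frozen metric $g_\flat$ is flat: in the coordinates $u'=e^{\kappa u}/\kappa$, $x'=xe^{-\kappa u}$, its first summand is $-2\varpi\,du'dx'$. The formula for the linearized Ricci tensor on flat space then gives, when $h(\pa_x,\cdot)=0$,
\begin{equation}
\label{EqL0}
\begin{split}
  \varpi x\,(\sfL_0h)_{AB}&=(\pa_u+\kappa D)Dh_{AB},\\
  2\varpi\,(\sfL_0h)_{xA}&=-\pa_x^2h_{uA},\\
  2\varpi\,(\sfL_0h)(\pa_u+\kappa D,\pa_x)&=-\pa_x^2h_{uu}-\varpi^2g_\flat^{AB}(\sfL_0h)_{AB}.
\end{split}
\end{equation}

\subsection{The constraint equations}

\begin{lemma}
\label{LemmaConstr}
Let $\Sigma'$ be a compact slab $\{t_*=0,\ r'\leq r\leq r''\}$, contained in the interior of a second such slab $\Sigma''$.
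\begin{enumerate}
\item The linearization of the constraint map at the data of $g$ is surjective on smooth sections over $\Sigma'$.
\item Consider a smooth family of smooth data on $\Sigma''$ which equals the data of $g$ for $\eps=0$ and satisfies the constraints up to $\cO(\eps^\infty)$ in $C^\infty$. Then, for small $\eps$, it differs on $\Sigma'$ by $\cO(\eps^\infty)$ in $C^\infty$ from a smooth family of solutions of the constraints.
\end{enumerate}
\end{lemma}

\begin{proof}
In terms of the induced metric $\gamma$ and the momentum tensor $\pi$, the constraint map is $(\mathrm{Scal}_\gamma-|\pi|^2+\frac12(\tr\pi)^2-2\Lambda,\ \dv\pi)$. As in \cite{CS06}, we consider corrections of the form
\[
  \bigl((1+\psi)\gamma,\ \pi+\cL_Y\gamma-(\dv Y)\gamma\bigr),\qquad(\psi,Y)|_{\pa\Sigma''}=0.
\]
The linearization in $(\psi,Y)$ is $(-2\Delta\psi,\Delta Y^\flat)$ plus terms of order at most one. This Dirichlet problem is Fredholm. Its cokernel consists of solutions of the adjoint system, and by unique continuation \cite{Aro57} no non-zero such solution vanishes on $\Sigma''\setminus\Sigma'$. Hence the range has a finite-dimensional complement consisting of smooth sections supported in $\Sigma''\setminus\Sigma'$. Restriction to $\Sigma'$ proves (1).

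For (2), the implicit function theorem in $C^{2,1/2}$ solves the constraints on $\Sigma''$ modulo this complement, with a correction which is smooth in $\eps$ and of size $\cO(\eps^\infty)$. The equation for $(\psi,Y)$ is elliptic, so the same holds in $C^\infty$.
\end{proof}

\subsection{The linearized equation with a source}

Let $\Upsilon(h)=\dv h-\frac12d\tr h$. Then
\[
  \sfL h=-\tfrac12Ph+\tfrac12\cL_{\Upsilon(h)^\sharp}g,\qquad\Upsilon(\sfL h)=0,
\]
where $P$ equals $\nabla^\alpha\nabla_\alpha$ plus curvature terms. We need one input from spectral theory. Let $\Sigma'=\{t_*=0,\ r_+-\delta\leq r\leq r_c+\delta\}$ with $\delta>0$ small. On tensors of a fixed azimuthal number, the spectral family $\hat P(\varsigma)=e^{i\varsigma t_*}Pe^{-i\varsigma t_*}$ over $\Sigma'$ is invertible on high order Sobolev spaces when $\Im\varsigma$ is large, and its inverse continues meromorphically to $\C$ as an operator on $C^\infty(\Sigma')$. This is the Fredholm theory of Vasy \cite{Vas13}, which Petersen--Vasy \cite{PV25} extended to the full subextremal range; see \cite[\S2]{HPV25} for symmetric 2-tensors. Lower order terms of the operator only shift the regularity threshold in that theory. We use no information on the location of the poles.

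\begin{lemma}
\label{LemmaSolve}
Let $f\in\cQ\cap\bigcup_q\cA^q$ be a symmetric 2-tensor with $\Upsilon(f)=0$. Then $\sfL h=f$ has a solution $h\in\cQ\cap\bigcup_q\cA^q$.
\end{lemma}

\begin{proof}
We may assume that $f$ satisfies \eqref{EqGenMode}, with frequency $\varsigma_0$.

\step{1}{existence} Use Lemma~\ref{LemmaConstr}(1) to solve the linearized constraints with source $f$ on $\Sigma'$. Complete the solution to Cauchy data for which $\Upsilon(\tilde h)=0$ on $\Sigma'$, and solve $P\tilde h=-2f$ on $[0,\infty)\times\Sigma'$. The constraints imply that the first derivatives of $\Upsilon(\tilde h)$ vanish on $\Sigma'$ as well. Since $\Upsilon(f)=0$, the one-form $\Upsilon(\tilde h)$ solves a homogeneous wave equation, and so it vanishes. By projection, we may assume that $\tilde h$ has azimuthal number $m'$.

By energy estimates, $\hat h(\varsigma)=\int_0^\infty e^{i\varsigma t_*}\tilde h\,dt_*$ exists for large $\Im\varsigma$. Both $\hat P\hat h+2\hat f$ and $\hat\Upsilon\hat h$ are polynomials in $\varsigma$, given by the Cauchy data, and $\hat f$ is rational with its only pole at $\varsigma_0$. Hence $\hat h$ continues meromorphically, and these identities persist. The tensor
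\[
  h=-i\operatorname{Res}_{\varsigma=\varsigma_0}\bigl(e^{-i\varsigma t_*}\hat h(\varsigma)\bigr)
\]
then satisfies \eqref{EqGenMode} for some $J$, as well as $Ph=-2f$ and $\Upsilon(h)=0$, on $\R\times\Sigma'$. We extend it to $M$ by solving $Ph=-2f$ with $r$ as the time function in $r<r_+$ and in $r>r_c$. By uniqueness for this Cauchy problem, \eqref{EqGenMode} and $\Upsilon(h)=0$ continue to hold. Thus $\sfL h=f$.

\step{2}{a polynomial bound at $\CH$} Let $w(x,y)$ be the vector of the coefficients of the powers of $u$ in $h$. The two Killing fields act on $w$ by constant matrices. By \eqref{EqDual}, and writing $\mu=-x\tilde\mu$ with $\tilde\mu>0$, the equation $Ph=-2f$ becomes
\[
  D^2w+A_1Dw-\frac{x}{\tilde\mu}\Delta w+xA_2w=\tilde f,\qquad\tilde f=\cO(x^{-q})\ \text{for some }q.
\]
Here $\Delta\leq0$ is the connection Laplacian of the metric $c^{-1}d\theta^2+b^{-2}c\sin^2\theta\,d\phi^2$ on $\Sph^2$. The operators $A_1$ and $A_2$ on $\Sph^2$ have orders $0$ and $1$, and they are smooth in $x\geq0$. With $\|w\|_j=\|(1-\Delta)^{j/2}w\|_{L^2(\Sph^2)}$, put
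\[
  I_j=\|Dw\|_j^2+\frac x{\tilde\mu}\|w\|_{j+1}^2+\|w\|_j^2,\qquad I_{-1}=0.
\]
The terms of top order cancel in $DI_j$. Furthermore, $\|A_1Dw\|_j\leq C\|Dw\|_j+C_jI_{j-1}^{1/2}$ and $\|xA_2w\|_j\leq C_jx^{1/2}I_j^{1/2}$. Therefore
\[
  |DI_j|\leq(C+C_jx^{1/2})I_j+C_jI_{j-1}+\|\tilde f\|_j^2,
\]
with $C$ independent of $j$. Gr\"onwall's inequality in $\log x^{-1}$ and induction give $I_j\leq C_j'x^{-C'}$, with $C'$ independent of $j$. Higher derivatives along $D$ are controlled by the equation. Thus $h\in\cA^{q'}$ for some $q'$.
\end{proof}

The next lemma removes the growth at $\CH$ by a change of gauge.

\begin{lemma}
\label{LemmaGauge}
Let $h\in\cQ\cap\bigcup_q\cA^q$. Suppose that near $\CH$,
\begin{equation}
\label{EqSource}
  \sfL h-f^0(u,y)\,du^2\in\cA^{\beta-1-}
\end{equation}
for some function $f^0$. Then there is a vector field $X\in\cQ$ such that $h+\cL_Xg\in\cB$.
\end{lemma}

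\begin{proof}
We construct $X$ near $\CH$ and then cut it off by a function of $x$. Adding $\cL_Xg$ does not change $\sfL h$.

\step{1}{transport along $\ell$} For a coordinate vector field $Z$,
\[
  (\cL_Xg)(\ell,Z)=\pa_x\,g(X,Z)+Z\,g(X,\ell)-2g(X,\nabla_\ell Z).
\]
Since $\nabla_\ell\ell=0$, the equation $(\cL_Xg)(\ell,\cdot)=-h(\ell,\cdot)$ first determines $g(X,\ell)$ by an integration in $x$. It then becomes a linear system of ordinary differential equations in $x$, with coefficients smooth up to $x=0$, for the other components. Solving it with zero data at a small positive value of $x$ preserves $\cQ$ and polynomial bounds. We may thus assume that $h(\pa_x,\cdot)=0$.

The homogeneous system has a solution, smooth up to $\CH$, for any prescribed $X|_{\CH}$. We call these solutions \emph{residual}. By \eqref{EqCHMetric}, they satisfy on $\CH$
\begin{equation}
\label{EqRes}
  (\cL_Xg)_{uu}=2\varpi(\kappa-\pa_u)X^x,\qquad\text{and}\quad(\cL_Xg)_{uA}=g_{AB}\pa_uX^B\ \ \text{if}\ X^x|_{\CH}=0.
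\end{equation}
The operators $\kappa-\pa_u$ and $\pa_u$ are invertible on exponential polynomials with frequencies in the lower half plane.

\step{2}{gaining half a power of $x$} Suppose that $h\in\cA^{q-1/2}$, where $q<\beta$ and $2q\notin\Z$. The term $f^0du^2$ does not contribute to the components which appear in \eqref{EqL0}. Hence \eqref{EqModel} and \eqref{EqSource} give
\[
  (\pa_u+\kappa D)Dh_{AB}=\cO(x^q),\qquad\pa_x^2h_{uA}=\cO(x^{q-3/2}),\qquad\pa_x^2h_{uu}=\cO(x^{q-1}).
\]
On the coefficients of $h$, the operator $-\kappa^{-1}\pa_u$ acts as a constant matrix whose eigenvalues have real parts at least $\beta$. Variation of constants therefore gives $Dh_{AB}=\cO(x^q)$. Integrating all three equations in $x$, we obtain
\begin{equation}
\label{EqGain}
\begin{gathered}
  h_{AB}=h_{AB}^0+\cO(x^q),\qquad h_{uA}=c_A+\cO(x^{q+1/2}),\\
  h_{uu}=c_u+x\,h_{uu}^0+\cO(x^{q+1}),
\end{gathered}
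\end{equation}
where $h_{AB}^0,c_A,c_u,h_{uu}^0$ are exponential polynomials in $u$ which do not depend on $x$.

\step{3}{iteration} Fix $q_0\in(0,\beta)$. We apply Step~2 with $q=q_0-j/2$, starting from a large $j$ and decreasing $j$ to $0$.

As long as $q<-1$, \eqref{EqGain} says that $h\in\cA^q$.

For $q=q_0-1$, the only obstruction to $h\in\cA^q$ is $c_u$. By \eqref{EqRes} we can cancel it by adding $\cL_Xg$ for a residual $X$. Since $\cL_Xg$ is smooth up to $\CH$, the new $h$ lies in $\cA^q$.

For $q=q_0-\frac12$, we have $c_u=0$ by the previous step, and the only obstruction is $c_A$. We cancel it using a residual $X$ with $X^x|_\CH=0$, which keeps $c_u=0$.

We now have $h\in\cA^{q_0-1/2}$, so $c_u=c_A=0$ in all further applications of \eqref{EqGain}. The choice $q=q_0$ gives $h\in\cA^0$. Thus Step~2 applies to every $q\in(0,\beta)$, and this gives \eqref{EqB}.
\end{proof}

\subsection{The nonlinear equation}

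\begin{proof}[Proof of Theorem~\ref{ThmNon}]
\step{1}{a formal solution} Lemma~\ref{LemmaGauge}, applied to $h$, gives $h_1$. Suppose that $h_1,\ldots,h_{k-1}\in\cQ\cap\cB$ are real and that, as a formal power series,
\[
  \cE\Bigl(g+\sum_{j<k}\eps^jh_j\Bigr)=-\eps^kf_k+\cO(\eps^{k+1}).
\]
Then $f_k\in\cQ$, and the contracted Bianchi identity gives $\Upsilon(f_k)=0$.

We claim that $f_k\in f^0(u,y)\,du^2+\cA^{\beta-1-}$. By the discussion preceding \eqref{EqModel}, and since $\beta<\frac12$, we may compute $f_k$ modulo $\cA^{\beta-1-}$ by replacing $g$ by $g_\flat$, dropping $\Lambda$ and the terms $h^1$ in \eqref{EqB}, and freezing $y$. The resulting metric has the form
\[
  -2\varpi\,du\,\bigl(dx-xF(u)\,du\bigr)+G_{AB}(u)\,dy^Ady^B.
\]
In the coordinates given by $du'=e^{\int F}du$ and $x'=xe^{-\int F}$, this is the plane wave $-2\varpi\,du'dx'+G_{AB}\,dy^Ady^B$. Its Ricci tensor is a function of $u$ times $du^2$, which proves the claim.

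Lemmas~\ref{LemmaSolve} and \ref{LemmaGauge} now give $h_k\in\cQ\cap\cB$ with $\sfL h_k=f_k$, and we may take its real part. This completes the induction.

\step{2}{initial data} By Borel's lemma, there is a smooth family of metrics, defined near a slab slightly larger than $\Sigma_0$, with Taylor series $g+\sum\eps^kh_k$. Its data satisfy the constraints up to $\cO(\eps^\infty)$. Lemma~\ref{LemmaConstr}(2) provides $d_\eps$.

\step{3}{evolution} We cover $M'=\{t_*\geq0,\ r\leq r_2\}$ by \emph{unit charts}. Where $x$ is small, these are the scaled charts \eqref{EqScaled}. Elsewhere, they are the time translates of finitely many fixed charts. In unit charts, $g$, $g^{-1}$ and $dt_*$ are uniformly bounded in $C^\infty$, and so are the transition maps between overlapping charts. Moreover, $dt_*$ is uniformly timelike. Indeed, by \eqref{EqTime} its squared norm in a scaled chart is $-3/(2\kappa\varpi\hat x)+\cO(x_0^{1/2})$.

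Let $\chi,\chi'$ be functions of $u+r$ in the interior, extended by $1$ to $r\geq r_+$. We require that they vanish for $u+r\leq u_0-2$, that $\chi'=1$ on $\cD$, and that $\chi=1$ near $\operatorname{supp}\chi'$. Given $N$, put
\[
  \hat g=g+\chi\sum_{k=1}^N\eps^kh_k.
\]
The $h_k$ decay in time and lie in $\cA^0$. Hence, uniformly in unit charts and with all derivatives,
\[
  \hat g-g=\cO(\eps),\qquad\chi'\cE(\hat g)=\cO(\eps^{N+1}).
\]

Let $V(g')$ be the vector field obtained by contracting the difference of the connections of $g'$ and $\hat g$ with $g'^{-1}$. We solve
\begin{equation}
\label{EqGauged}
  \cE(g')-\tfrac12\cL_{V(g')}g'=(1-\chi')\cE(\hat g)
\end{equation}
on $M'$. This is a quasilinear wave equation for $w=g'-\hat g$, and its inhomogeneous term is $-\chi'\cE(\hat g)$. On $\Sigma_0$, we choose the Cauchy data so that $g'$ induces $d_\eps$, has the same lapse and shift as $\hat g$, and satisfies $V(g')=0$. The data of $w$ are then $\cO(\eps^{N+1})$ in $C^\infty$. We extend them to $M'\cap\{t_*=0\}$ with fixed compact support and the same bounds.

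Let $e(t)$ be the supremum, over all unit charts, of the $H^5\times H^4$ norm of the Cauchy data of $w$ at $t_*=t$. We apply local existence, the energy estimate, and finite speed of propagation \cite{Rin09} in each chart. No boundary condition is needed at $r=r_2$, since this is a spacelike future boundary. We obtain constants $t_1,\delta_1,C>0$ such that, if $e(t)\leq\delta_1$, the smooth solution extends to time $t+t_1$ and
\[
  \sup_{[t,t+t_1]}e\leq C\bigl(e(t)+\eps^N\bigr).
\]
These constants depend only on $g$, provided $\eps$ is small depending on $N$.

We iterate this estimate $\lceil T/t_1\rceil$ times, where $T=\Theta\log\eps^{-1}$. If $N$ is large, the solution exists up to time $T$, with $e\leq\eps^{N-C_1}$, where $C_1$ depends on $\Theta$ but not on $N$. Passing from unit charts to the coordinates $(u,x,y)$ costs at most a factor $x^{-3}$ in $C^2$, and $x^{-3}\lesssim\eps^{-2\kappa\Theta}$ on $\cD_T$. For large $N$, we therefore have $\|w\|_{C^2(\cD_T)}\leq\eps^2$. This is \eqref{EqExp} with $g_\eps=g'$.

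\step{4}{removing the gauge} The function $t_*$ is a time function for $g'$, because $g'$ is close to $g$ in unit charts. By \eqref{EqB} and \eqref{EqExp}, we also have $|g'-g|\lesssim\eps$ on $\cD_T$. The differentials $dr$ on $\{r=r_2\}$ and $d(u+r)$ on $\{u+r=u_0\}$ are uniformly timelike for $g$ by \eqref{EqDual}, so these hypersurfaces remain spacelike future boundaries. Thus $\Sigma_0$ is a Cauchy hypersurface for $(\cD_T,g')$.

On $\cD_T$ the right hand side of \eqref{EqGauged} vanishes. By the Bianchi identity, $V(g')$ solves a homogeneous wave equation there, and its Cauchy data vanish by the constraints. Hence $V(g')=0$ and $\cE(g')=0$ on $\cD_T$.
\end{proof}

\section{Application to the Cauchy horizon}
\label{SA}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
We apply Theorem~\ref{ThmNon} to the solution $h$ and the number $\beta$ of Theorem~\ref{ThmMode}. Given $N_0$, choose $\Theta$ so that
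\begin{equation}
\label{EqTheta}
  \tfrac14\kappa\Theta(1-2\beta)>N_0+1.
\end{equation}
Part (1) follows from \eqref{EqB} and \eqref{EqExp}. For part (2), we bound one curvature component from below, and then bound it from above in terms of the connection.

\step{1}{the curvature} Choose $\varphi_1\in C_c^\infty(\cU\cap\cC)$, supported away from the axis, and $\varphi_2\in C_c^\infty((1,2))$, such that
\[
  \int\varphi_1\Psi\,du\,dy\neq0,\qquad\int\varphi_2(\hat x)\,\hat x^{\bar\zeta-2}\,d\hat x\neq0.
\]
Let $x_0=e^{-\kappa T/2}=\eps^{\kappa\Theta/2}$ and $\varphi=\varphi_1(u,y)\varphi_2(x/x_0)$. By \eqref{EqTime}, $\operatorname{supp}\varphi\subset\cU\cap\cD_T$ for small $\eps$.

Fix $\delta\in(0,\beta)$ so small that $\eps x_0^{-\delta}\to0$. On $\operatorname{supp}\varphi$ and in the coordinates $(u,x,y)$, we have
\[
  |h_k|\lesssim1,\qquad|\pa h_k|\lesssim x^{\beta-1-\delta},\qquad|\pa^2h_k|\lesssim x^{\beta-2-\delta}
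\]
by \eqref{EqB}. In particular, the Christoffel symbols of $g_\eps$ are bounded by $Cx_0^{-1}$ there. The curvature tensor is linear in the second derivatives of the metric and quadratic in the first derivatives. Since $\sfT h_1=\sfT h$, the expansions \eqref{EqExp} and \eqref{EqTh} give
\[
  R_\eps:=\Riem(g_\eps)(\ell,\sfm,\ell,\sfm)=\eps x^{\bar\zeta-2}\Psi+\cO(\eps x^{\beta-1})+\cO(\eps^2x^{\beta-2-\delta}).
\]
Both error terms are $o(\eps x_0^{\beta-2})$. Therefore
\begin{equation}
\label{EqLower}
  \Bigl|\int\varphi R_\eps\,du\,dx\,dy\Bigr|\gtrsim\eps x_0^{\beta-1}.
\end{equation}

\step{2}{the connection} Let $e_i$ be a frame as in the statement. By Cartan's structure equation,
\[
  R_\eps=F_i^j\,\bigl(d\Gamma^i_j+\Gamma^i_k\wedge\Gamma^k_j\bigr)(\ell,\sfm),\qquad F_i^j=e^j(\sfm)\,g_\eps(e_i,\ell).
\]
The functions $F_i^j$ are bounded. Differentiating them with the connection of $g_\eps$ and using the bound on the Christoffel symbols gives $|dF_i^j|\lesssim|\Gamma|+x_0^{-1}$ on $\operatorname{supp}\varphi$. Also $|d\varphi|\lesssim x_0^{-1}$, and $\operatorname{supp}\varphi$ has volume $\cO(x_0)$. Integration by parts in the term $d\Gamma^i_j$ thus yields
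\[
  \Bigl|\int\varphi R_\eps\,du\,dx\,dy\Bigr|\lesssim\int_{\operatorname{supp}\varphi}\bigl(x_0^{-1}|\Gamma|+|\Gamma|^2\bigr)\lesssim x_0^{-1/2}\|\Gamma\|_{L^2}+\|\Gamma\|_{L^2}^2.
\]
The constants depend on the frame only through $C_0$. Comparing with \eqref{EqLower}, we obtain
\[
  \|\Gamma\|_{L^2}\gtrsim\min\bigl(\eps x_0^{\beta-1/2},(\eps x_0^{\beta-1})^{1/2}\bigr)=\eps x_0^{\beta-1/2}=\eps^{1-\kappa\Theta(1-2\beta)/4}.
\]
By \eqref{EqTheta}, this gives $\|\Gamma\|_{L^2}\geq\eps^{-N_0}$ for small $\eps$.
\end{proof}

\end{document}
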